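\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sR}{\mathsf R}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\title{Asymptotics of the Casimir Force\\ between Closely Spaced Perfect Conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $D_1$ and $D_2$ be disjoint closed subsets of $\R^3$ facing each other across a narrow gap. Writing $x=(x',x_3)$, we suppose that there are constants $0<r_0<1\le K$ and $C^3$ functions $-r_0\le f<g\le r_0$ on $\{|x'|<4r_0\}$, with derivatives of orders one to three bounded by $K$, such that, with $\delta:=g-f$,
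\begin{equation}\label{geom}
\begin{gathered}
D_1=\{x_3\le f\},\quad D_2=\{x_3\ge g\}\quad\text{in }\{|x'|<4r_0,\ |x_3|<4r_0\},\\
|\nabla f|^2+|\nabla g|^2\le K\delta\ \text{ for }|x'|<r_0,\qquad \operatorname{diam}D_2\le K,\\
\dist(x,D_1)+\dist(x,D_2)\ge 1/K\quad\text{unless }|x'|<r_0\text{ and }|x_3|<2r_0.
\end{gathered}
\end{equation}
We put $M:=\R^3\setminus(D_1\cup D_2)$ and $m:=(f+g)/2$.

If $D_1$ and $D_2$ are uncharged perfect conductors, the vacuum fluctuations of the electromagnetic field produce a force between them. We recall its usual definition at zero temperature, in units $\hbar=c=1$; see \cite{DLP,RIIJJ}. For $\kappa>0$ let $\Gamma_\kappa=(\curl\curl+\kappa^2)^{-1}$ in $L^2(M)$, the form domain being the closure $H_0(\curl,M)$ of $C_c^\infty(M)$. Let $\Gamma^0_\kappa$ be the same operator in $\R^3$. Their difference has a smooth kernel in $M\times M$. Set
\begin{equation}\label{defT}
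\begin{gathered}
\mathbf E(x)=-\frac1\pi\int_0^\infty\kappa^2(\Gamma_\kappa-\Gamma^0_\kappa)(x,x)\,d\kappa,\\
\mathbf B(x)=\frac1\pi\int_0^\infty\big[\curl(\Gamma_\kappa-\Gamma^0_\kappa)\curl\big](x,x)\,d\kappa,\\
T=\tfrac12\tr(\mathbf E+\mathbf B)\,I-\mathbf E-\mathbf B .
\end{gathered}
\end{equation}
The stress tensor $T$ is smooth and divergence free in $M$; proofs are given in the Appendix. The vertical component of the \emph{Casimir force} on $D_2$ is the flux
\begin{equation}\label{defF}
\mathcal F:=\sum_{j=1}^3\int T_{3j}\,\partial_j\chi\,dx,
\end{equation}
where $\chi\in C_c^\infty(\R^3)$ is any function equal to $1$ near $D_2$ and to $0$ near $D_1$. A negative value means attraction.

Casimir \cite{C} found that parallel plates at distance $\delta$ attract with the pressure $\pi^2/(240\delta^4)$. Most experiments use curved bodies, and are interpreted through the \emph{proximity force approximation}, which goes back to Derjaguin \cite{D} and integrates this pressure over the gap. For spheres and cylinders, corrections were obtained by formal expansion of multipole series, starting with Bordag \cite{B}. For a conducting sphere above a plane, Bordag and Nikolaev \cite{BN} found logarithmic terms in the first correction, while the later computation of Teo, Bordag and Nikolaev \cite{TBN} found none. For general shapes, Fosco, Lombardo and Mazzitelli \cite{FLM} proposed that the approximation is the first term of an expansion in derivatives of the surfaces. Assuming that such an expansion exists, Bimonte, Emig, Jaffe and Kardar \cite{BEJK} determined its second term for perfect conductors. Their prediction is that $\mathcal F$ is close to
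\begin{equation}\label{Floc}
\mathcal F_{\rm loc}:=-\frac{\pi^2}{240}\int_{|x'|<r_0}\frac{1+\beta|\nabla\delta|^2+2\nabla f\cdot\nabla g}{\delta^4}\,dx',
\qquad \beta=\frac23-\frac{10}{\pi^2}.
\end{equation}
Numerical work for a sphere at distance $\eps$ from a plane points to a further correction of relative order $\eps^{3/2}$ \cite{HIM}; see \cite{HSMI} for a formal argument for this power.

Rigorous constructions of the stress tensor and of the interaction energy are available \cite{St,SW}. To our knowledge, however, none of the asymptotic statements above has been proved for general shapes, not even the leading term, and the exact coefficient of the $\eps^{3/2}$ correction has not been identified. In this paper we prove the prediction (\ref{Floc}) with a remainder of optimal order, and we determine the next term.

\begin{thm}\label{thm1}
Assume (\ref{geom}). There is a constant $C$, depending only on $r_0$ and $K$, such that
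\[
|\mathcal F-\mathcal F_{\rm loc}|\le C\int_{|x'|<r_0}\delta^{-5/2}\,dx'.
\]
\end{thm}

\begin{rem}
In particular $\mathcal F=-(1+o(1))\frac{\pi^2}{240}\int\delta^{-4}$ as $\min\delta\to0$, so the bodies attract at short distance. No convexity is assumed, and no smoothness away from the gap. The bound on the slopes in (\ref{geom}) holds, with a larger $K$, whenever $f\le0\le g$, since a nonnegative $C^2$ function satisfies $|\nabla g|^2\le Cg$ in the interior.
\end{rem}

Next let $D_1$ be closed and $D_2^*$ compact, with $D_1\cap D_2^*=\{0\}$. Suppose that near the origin they are $\{x_3\le f\}$ and $\{x_3\ge g^*\}$, where $f,g^*\in C^3$ vanish at $0$ together with their gradients, and
\[
\Theta:=\nabla^2(g^*-f)(0)\quad\text{is positive definite.}
\]
For small $\eps>0$ the pair $D_1$, $D_2=D_2^*+\eps e_3$ satisfies (\ref{geom}) with $r_0$, $K$ independent of $\eps$, and we may assume $\delta\ge\eps+|x'|^2/K$. On $\R^2$ define
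\[
w(X')=1+\tfrac12X'\cdot\Theta X',\qquad W=w^{1/2}\Delta w^{-1/2}.
\]
Then $-\Delta+W\ge0$. Let $\sR_\kappa=(-\Delta+W+\kappa^2)^{-1}$ and $\sR^0_\kappa=(-\Delta+\kappa^2)^{-1}$ in $L^2(\R^2)$, and set, using the Hilbert--Schmidt norm,
\begin{equation}\label{defc}
c(\Theta):=\frac1{2\pi}\int_0^\infty\kappa^2\,\big\|\sR_\kappa^{1/2}\,W\,\sR^0_\kappa\big\|_{HS}^2\,d\kappa .
\end{equation}

\begin{thm}\label{thm2}
In this situation $0<c(\Theta)<\infty$, and as $\eps\to0$,
\[
\mathcal F=\mathcal F_{\rm loc}-c(\Theta)\,\eps^{-3/2}+o(\eps^{-3/2}).
\]
\end{thm}

Since $\int\delta^{-5/2}$ is of order $\eps^{-3/2}$ here, the remainder in Theorem \ref{thm1} cannot be improved.

\begin{cor}\label{cor}
For two balls of radii $R_1,R_2$ at distance $\eps$, and $1/R=1/R_1+1/R_2$,
\[
\mathcal F=-\frac{\pi^3R}{360\,\eps^3}\bigg[1+\Big(\frac16-\frac{10}{\pi^2}\Big)\frac\eps R-\frac{\eps}{2(R_1+R_2)}
+c_*\Big(\frac\eps R\Big)^{3/2}+o(\eps^{3/2})\bigg],
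\]
where $c_*=360\,c(I)/\pi^3>0$ is an absolute constant. The case $R_1=\infty$ of a half space is included.
\end{cor}

The method comes from the work of Bao, Li and Yin \cite{BLY} on the electrostatic field between two perfect conductors. They express the flux that governs the field as an energy, and show that it is comparable to $\int dx'/\delta$. One inequality is obtained from the function
\begin{equation}\label{wbar}
\overline w=(x_3-f)/\delta,
\end{equation}
which is linear across the gap, and the other by minimizing on each vertical segment. We show that $T(x)$, too, is a finite combination of energies, now of a perfect conductivity problem for two-forms in $\R^4$. We straighten the gap by linear interpolation and enclose these energies between two explicit trial fields, as in Prager and Synge \cite{PS}. Exactly solvable configurations then give the coefficients, so no expansion has to be assumed.

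For Theorem \ref{thm2}, the constant potential difference between the conductors in \cite{BLY} is replaced by a slowly varying voltage $v$. The two inequalities of \cite{BLY} show that its energy is $\int|\nabla v|^2/\delta$, and the fluctuations of $v$ produce the term $c(\Theta)\eps^{-3/2}$. A comparable reduction to a weighted equation appears in the insulated conductivity problem \cite{DLY}.

Theorem \ref{thm1} is proved in Section 1, and Theorem \ref{thm2} and its corollary in Section 2. The Appendix contains the basic properties of the stress tensor.

\section{Proof of Theorem \ref{thm1}}

We add a Euclidean time variable $x_0$. For an open set $N\subset\R^4$, let $\mathcal X(N)$ be the closure in $L^2(\R^4;\Lambda^2)$ of $\{dA: A\in C_c^\infty(N;\Lambda^1)\}$. Let $\Pi_N$ be the orthogonal projection onto $\mathcal X(N)$, and put $H_N=\Pi_N-\Pi_{\R^4}$. Norms and inner products without subscript are those of $L^2$. The energy of a source $G$ is
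\[
Q_N(G):=\la G,\Pi_NG\ra=\sup_{F\in\mathcal X(N)}\big(2\la G,F\ra-\|F\|^2\big).
\]
The operator $H_N$ has a smooth kernel in $N\times N$. With $H_{ij,kl}=(dx_i\wedge dx_j)\cdot H_N(x,x)(dx_k\wedge dx_l)$, $0\le i,j,k,l\le3$, we define
\[
T^N(x):=\Big(\sum_kH_{ik,jk}\Big)_{ij}-\frac14\Big(\sum_{k,l}H_{kl,kl}\Big)I .
\]
Greek indices run over $0,1,2$. Thus
\begin{equation}\label{T33}
T^N_{33}=\frac12\sum_\alpha H_{\alpha3,\alpha3}-\frac12\sum_{\alpha<\alpha'}H_{\alpha\alpha',\alpha\alpha'} .
\end{equation}
The following lemma is proved in the Appendix.

\begin{lem}\label{basic}
\begin{enumerate}
\item If $\varphi\in C_c^\infty(N)$ is radial about $x$ and has integral $1$, then for every constant two-form $\omega$,
\[
\omega\cdot H_N(x,x)\omega=Q_N(\varphi\omega)-Q_{\R^4}(\varphi\omega).
\]
Moreover $\dv T^N=0$ and $|T^N(x)|\le C\dist(x,\partial N)^{-4}$.
\item If $N=\R\times M$, then $(T^N_{ij})_{1\le i,j\le3}$ is the tensor $T$ of (\ref{defT}).
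\item Removing a point from $N$ does not change $T^N$. If $\Psi$ is an isometry, a dilation or the inversion $x/|x|^2$, and $D\Psi(x)=\lambda O$ with $O$ orthogonal, then $T^N(x)=\lambda^4O^{T}T^{\Psi(N)}(\Psi x)O$.
\item Let $N$ be a wedge of opening $\pi/n$, $n\in\mathbb N$, $n\ge2$, bisected by $\{x_3=0\}$. On the bisector, at distance $\varrho$ from the edge,
\[
T^N_{33}=-\frac{(n^2-1)(n^2+11)}{240\pi^2\varrho^4}.
\]
\end{enumerate}
\end{lem}

We first study a gap of unit thickness. Write points of $\R^4$ as $(y,z)$ with $y\in\R^3$. For $\mu>0$ put $L=1/(40\mu)$. We call $N$ a \emph{$\mu$-gap} if there are $C^3$ functions $\hat f,\hat g$ on $\{|y|\le2L\}$ such that $N$ contains $\{|y|<2L,\ \hat f<z<\hat g\}$, $N$ does not meet the two graphs, $\hat g(0)=-\hat f(0)=\frac12$, and
\[
|\nabla\hat f(0)|,|\nabla\hat g(0)|\le\mu,\qquad|\nabla^2\hat f|,|\nabla^2\hat g|\le\mu^2,\qquad|\nabla^3\hat f|,|\nabla^3\hat g|\le\mu^4 .
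\]
The rest of $N$ is arbitrary. Put $\hat\delta=\hat g-\hat f$ and $\hat m=(\hat f+\hat g)/2$. Note that $|\hat\delta-1|\le1/8$. The flux density through the middle surface at the origin is
\[
\tau(N):=T^N_{33}(0)-\sum_\alpha T^N_{3\alpha}(0)\,\partial_\alpha\hat m(0).
\]

\begin{prop}\label{local}
There is $\mu_0>0$ such that every $\mu$-gap with $\mu\le\mu_0$ satisfies
\[
\tau(N)=-\frac{\pi^2}{240}\Big(1+c_1|\nabla\hat\delta|^2+c_2\Delta\hat\delta+2|\nabla\hat m|^2\Big)\Big|_{y=0}+O(\mu^3),
\]
where $c_1=\frac13+\frac{10}{\pi^2}$ and $c_2=-\frac1{18}-\frac{20}{3\pi^2}$.
\end{prop}

In Sections 1.1 and 1.2 all constants are absolute.

\subsection{Estimate of the energy}

Fix a smooth radial function $\varphi$ on $\R^4$ of integral $1$, supported in the ball of radius $1/4$. Let $S=\R^3\times(-\frac12,\frac12)$ and $\la y\ra=(1+|y|^2)^{1/2}$. We extend a two-form $G$ on $S$ to $\R^3\times(\R/2\mathbb Z)$ so that it changes sign under pull-back by $z\mapsto1-z$, and set
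\[
A[G]=d^*(-\Delta)^{-1}G,\qquad B[G]=d(-\Delta)^{-1}G,\qquad PG=dA[G].
\]
Then $G=PG+d^*B[G]$, and $P$ is an orthogonal projection in $L^2(S)$. By oddness, the tangential components of $A[G]$ vanish on $\partial S$. The pull-back $\mathcal S$ by $(y,z)\mapsto(-y,z)$ is unitary and commutes with $P$.

\begin{lem}\label{slab}
We have
\begin{equation}\label{wt}
\|\la y\ra\nabla A[G]\|+\|\la y\ra\nabla B[G]\|+\|A[G]\|+\|B[G]\|\le C\|\la y\ra G\| .
\end{equation}
For $G=\varphi\omega$, $|\omega|=1$, the forms $A[G]$, $B[G]$ are $O(\la y\ra^{-2})$ and their gradients are $O(\la y\ra^{-3})$. After the $z$-independent Fourier mode is subtracted, they and their gradients decay faster than any power.
\end{lem}

\begin{proof}
The gradients are given by the multipliers $\xi_i\xi_j/|\xi|^2$, $\xi\in\R^3\times\pi\mathbb Z$. For $\xi_3\ne0$ these are smooth in $(\xi_0,\xi_1,\xi_2)$, with derivatives bounded uniformly in $\xi_3$. Plancherel's theorem gives the weighted bound for these modes, and their rapid decay when $G=\varphi\omega$. For $\xi_3=0$ we have products of Riesz transforms in $\R^3$, which are bounded in $L^2$ and in $L^2(|y|^2dy)$ by \cite{Stein}. The decay of this mode is that of the derivatives of a Newtonian potential. Finally, Hardy's inequality $\|v\|\le\frac23\||y|\nabla_yv\|$ bounds $A[G]$ and $B[G]$ for compactly supported $G$, and the general case follows by density.
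\end{proof}

To straighten the gap, fix a smooth function $\eta$ on $\overline S$, even in $y$, such that $\eta(y,\frac12)=1$, $\eta(y,-\frac12)=0$, $\eta=0$ in the ball of radius $1/4$, and $\eta=z+\frac12$ for $|y|\ge1$. Define
\[
\Phi(y,z)=(y,z+\psi),\qquad\psi=\eta(y,z)\big(\hat g(y)-\tfrac12\big)+\eta(y,-z)\big(\hat f(y)+\tfrac12\big).
\]
For small $\mu$, $\Phi$ is a diffeomorphism of $S\cap\{|y|<2L\}$ onto the region between the graphs. It is the identity on the support of $\varphi$, and for $|y|\ge1$ it is linear in $z$, as in (\ref{wbar}). On that region,
\[
\int|F|^2=\int a\,\Phi^*F\cdot\Phi^*F ,
\]
where $a$ is symmetric and uniformly positive. It is a smooth function of $\nabla\psi$, equal to $I$ when $\nabla\psi=0$. Put
\[
b=(a-I)\mathbf 1_{|y|<L},\qquad b^\pm=\tfrac12(b\pm\mathcal Sb\mathcal S),\qquad t=\mu\la y\ra .
\]
We give weight one to the slopes $\nabla\hat f(0),\nabla\hat g(0)$ and weight two to the Hessians at $0$.

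\begin{lem}\label{coef}
There are symmetric matrix fields $b_1,b_2$ on $S$, which are universal polynomials of weights $1$ and $2$ in the slopes and Hessians, such that $|b_j|\le Ct^j$, $\mathcal Sb_j\mathcal S=(-1)^jb_j$, and
\begin{equation}\label{b}
\begin{aligned}
|b^-|&\le C\min(t,1),&|b^--b_1|&\le C\min(t^3,t),\\
|b^+|&\le C\min(t^2,1),&|b^+-b_2|&\le C\min(t^4,t^2).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
For $|y|<L$ we have $t\le C$. Taylor's formula writes $\nabla\psi$ as a term of weight one and size $O(t)$, plus a term of weight two and size $O(t^2)$, plus $O(t^4)$. Hence $a-I=b_1+b_2+b_3+O(t^4)$, where $b_j=O(t^j)$ has weight $j$ and is defined on all of $S$. Reflecting the geometry by $y\mapsto-y$ replaces $a$ by $\mathcal Sa\mathcal S$. It reverses the slopes and preserves the Hessians, so $\mathcal Sb_j\mathcal S=(-1)^jb_j$. This gives (\ref{b}) for $|y|<L$. For $|y|\ge L$ we have $b=0$ and $t\ge1/40$.
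\end{proof}

We shall use repeatedly that
\begin{equation}\label{int}
\begin{gathered}
\int_{\R^3}\frac{t^p}{\la y\ra^{6}}\,dy\le C\mu^p\quad(0\le p<3),\\
\int_{\R^3}\frac{\min(t^p,t^q)}{\la y\ra^{6}}\,dy\le C\mu^3\quad(0\le q<3<p).
\end{gathered}
\end{equation}

\begin{lem}\label{energy}
Let $|\omega|=1$ and $U=P(\varphi\omega)$. Then
\[
Q_N(\varphi\omega)=\|U\|^2-\la(b_1+b_2)U,U\ra+\|Pb_1U\|^2+\mathcal E(\omega),\qquad|\mathcal E(\omega)|\le C\mu^{5/2}.
\]
If $\omega=dx_i\wedge dx_j$, then $\la b_1U,U\ra=0$ and $|\mathcal E(\omega)|\le C\mu^3$.
\end{lem}

\begin{proof}
Let $V=P(bU)$ and $V^\pm=P(b^\pm U)$. Since $|U|\le C\la y\ra^{-3}$, (\ref{wt}), (\ref{b}) and (\ref{int}) give
\begin{equation}\label{V}
\|V\|^2\le C\mu^2,\qquad\|tb^\pm U\|^2+\|tV^\pm\|^2+\|V^+\|^2\le C\mu^3 .
\end{equation}

Step 1. Let $A=A[\varphi\omega-bU]$ and $B=B[\varphi\omega-bU]$. Take $\zeta(y)=\zeta_0(y/L)$, where $\zeta_0$ is a fixed cut-off supported in the unit ball and equal to $1$ for $|y|\le\frac12$. Our trial fields are
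\[
\begin{aligned}
F&=d(\zeta A)=U-V+h,& h&=d((\zeta-1)A),\\
F^*&=\varphi\omega-d^*(\zeta B)=U-V+bU+h^*,\qquad& h^*&=d^*((1-\zeta)B).
\end{aligned}
\]
Both are supported in $|y|\le L$. The errors $h,h^*$ are supported in $|y|\ge L/2$. Lemma \ref{slab} bounds their squared norms by $CL^{-3}+CL^{-2}\|\la y\ra bU\|^2\le C\mu^3$. Therefore the residual
\[
r:=F^*-aF=bV+h^*-(I+b)h\quad\text{satisfies}\quad\|r\|^2\le C\mu^3 .
\]

Step 2. As the tangential part of $\zeta A$ vanishes on $\partial S$, its extension by zero has exterior derivative in $L^2$. Contracting in $z$ and mollifying, we see that $(\Phi^{-1})^*F\in\mathcal X(N)$. If $A'\in C_c^\infty(N)$, then $\Phi^*A'$ vanishes near $\partial S$ over $|y|\le L$, so $\la d^*(\zeta B),d\Phi^*A'\ra=0$. Hence $\la\varphi\omega,F'\ra=\la F^*,\Phi^*F'\ra$ for all $F'\in\mathcal X(N)$. Writing the competitors in the definition of $Q_N$ as $(\Phi^{-1})^*F+F'$, we obtain the identity
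\begin{equation}\label{Z}
\begin{gathered}
Q_N(\varphi\omega)=2\la\varphi\omega,F\ra-\la aF,F\ra+Z,\\
Z:=\sup_{F'\in\mathcal X(N)}\big(2\la r,\Phi^*F'\ra-\|F'\|^2\big).
\end{gathered}
\end{equation}
Clearly $0\le Z\le C\|r\|^2$. Insert $F=U-V+h$ and use $\la bU,V\ra=\|V\|^2$. This gives
\begin{equation}\label{Q}
Q_N(\varphi\omega)=\|U\|^2-\la bU,U\ra+\|V\|^2-\la bV,V\ra+Z_1+Z,
\end{equation}
where $Z_1=-\la(I+b)(2U-2V+h),h\ra$. On the support of $h$ the norm of $U-V$ is at most $C\mu^{3/2}$. So $|Z_1|+Z\le C\mu^3$.

Step 3. We have $|b-b_1-b_2|\le Ct^{5/2}$, $\|(b-b_1)U\|\le C\mu^{3/2}$ and $\|b_1U\|\le C\mu$. Also $|\la bV,V\ra|\le C\|tV\|\|V\|$. With (\ref{int}) and (\ref{V}), these show that $|\mathcal E(\omega)|\le C\mu^{5/2}$.

Now let $\omega=dx_i\wedge dx_j$. Then $U$ is an eigenvector of $\mathcal S$. The field $V^+$ has the same parity as $U$, and $V^-$ has the opposite one. Discarding inner products between fields of opposite parity, we get $\la b_1U,U\ra=0$ and
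\begin{equation}\label{E}
\begin{aligned}
\mathcal E(\omega)={}&-\la(b^+-b_2)U,U\ra-2\la t^{-1}(b_1-b^-)U,tV^-\ra\\
&-\|P(b_1-b^-)U\|^2+\|V^+\|^2-\la b^+V^-,V^-\ra\\
&-\la b^+V^+,V^+\ra-2\la b^-V^-,V^+\ra+Z_1+Z .
\end{aligned}
\end{equation}
Each term is $O(\mu^3)$ by (\ref{b}), (\ref{int}) and (\ref{V}).
\end{proof}

\subsection{Computation of the coefficients}

\begin{proof}[Proof of Proposition \ref{local}]
By Lemma \ref{basic}(1), Lemma \ref{energy} and polarization, every entry of $T^N(0)$ is a universal polynomial of weight at most two in the slopes and Hessians, up to $O(\mu^{5/2})$. Such a polynomial is unique, as one sees by letting $\mu\to0$ along gaps bounded by quadratic graphs. It therefore inherits the covariance of $T^N$ under $O(3)$ and under $z\mapsto-z$.

In particular the polynomial for $T^N_{3\alpha}(0)$ is odd under $y\mapsto-y$, so it has weight exactly one. Using (\ref{T33}), we conclude that
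\begin{equation}\label{tau}
\tau(N)=\mathcal P+\frac12\sum_\alpha\mathcal E(dy_\alpha\wedge dz)-\frac12\sum_{\alpha<\alpha'}\mathcal E(dy_\alpha\wedge dy_{\alpha'})+O(\mu^{7/2}),
\end{equation}
where $\mathcal P$ has weight at most two. Thus $\tau(N)=\mathcal P+O(\mu^3)$. The polynomial $\mathcal P$ is invariant under $O(3)$ and under $(\hat\delta,\hat m)\mapsto(\hat\delta,-\hat m)$. Hence
\[
\mathcal P=p_0+p_1|\nabla\hat\delta(0)|^2+p_2\Delta\hat\delta(0)+p_3|\nabla\hat m(0)|^2 .
\]
We determine the constants from three families of gaps.

(i) The wedge $|z|<\frac12+y_1\tan\frac\vartheta2$, $\vartheta=\pi/n$, is a $\mu$-gap with $\mu=\vartheta$. Here $k:=|\nabla\hat\delta|=2\tan\frac\vartheta2$, and the origin is at distance $1/k$ from the edge. By Lemma \ref{basic}(4),
\[
\tau=-\frac{\pi^2}{240}\Big(\frac k\vartheta\Big)^4\Big(1+\frac{10\vartheta^2}{\pi^2}+O(\vartheta^4)\Big)
=-\frac{\pi^2}{240}\big(1+c_1k^2+O(k^4)\big).
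\]
So $p_0=-\pi^2/240$ and $p_1=c_1p_0$.

(ii) The slab $S$ is a $\mu$-gap for every $\mu$. By this and symmetry, $T^Se_3=p_0e_3$ on $\{z=0\}$. The tilted slab $|z-k\cdot y|<\frac12$, $k\in\R^3$, has width $(1+|k|^2)^{-1/2}$ and normal $(-k,1)$. By Lemma \ref{basic}(3), $\tau=p_0(1+|k|^2)^2$. So $p_3=2p_0$.

(iii) The inversion maps the exterior $N$ of the two closed unit balls centred at $(0,\pm1)$ onto $S\setminus\{0\}$. At a point $(y,0)$ with $|y|=\varrho$ small, Lemma \ref{basic}(3) gives $T^N_{33}=p_0\varrho^{-8}$. The thickness there is $\delta=2-2\sqrt{1-\varrho^2}$. After dilation by $1/\delta$ about this point we have a $\mu$-gap with $\mu=2\varrho$ and $\hat m=0$. Up to $O(\varrho^4)$,
\[
\tau=\delta^4p_0\varrho^{-8}=p_0(1+\varrho^2),\qquad|\nabla\hat\delta(0)|^2=4\varrho^2,\qquad\Delta\hat\delta(0)=6\varrho^2 .
\]
Hence $4p_1+6p_2=p_0$, that is, $p_2=c_2p_0$.
\end{proof}

The wedge formula used in (i) is known \cite{DC}. Conformal invariance has been used before to treat conducting three-spheres in $\R^4$ \cite{Bi}.

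\subsection{Estimate of $\mathcal F$}

\begin{proof}[Proof of Theorem \ref{thm1}]
Constants now depend on $r_0$ and $K$. Take a smooth $\theta$ equal to $1$ on $\{|x'|,|x_3|\le2r_0\}$ and supported in $\{|x'|,|x_3|<3r_0\}$. Take a smooth $\chi_0$ equal to $1$ where $\dist(\cdot,D_2)\le\frac1{4K}$ and to $0$ where $\dist(\cdot,D_2)\ge\frac1{2K}$. By mollification, (\ref{defF}) holds for
\[
\chi=\theta\,\mathbf 1_{x_3>m(x')}+(1-\theta)\chi_0 .
\]
By (\ref{geom}), $\delta\ge1/K$ for $|x'|\ge r_0$. Apart from its part on the surface $\{x_3=m,\ |x'|<r_0\}$, the measure $\nabla\chi$ has bounded mass and is supported at distance at least $1/C$ from $D_1\cup D_2$. So Lemma \ref{basic} gives
\begin{equation}\label{flux}
\mathcal F=\int_{|x'|<r_0}\mathcal T\,dx'+O(1),\qquad\mathcal T(x'):=\Big(T_{33}-\sum_{j=1}^2T_{3j}\partial_jm\Big)(x',m(x')).
\end{equation}

Fix $|x'|<r_0$. Translate $(0,x',m(x'))$ to the origin and dilate $\R\times M$ by $1/\delta(x')$. If $\delta(x')$ is small, the result $N$ is a $\mu$-gap with $\mu=(K\delta(x'))^{1/2}$, and $\mathcal T(x')=\delta(x')^{-4}\tau(N)$. Proposition \ref{local} yields
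\begin{equation}\label{point}
\mathcal T=-\frac{\pi^2}{240\,\delta^4}\big(1+c_1|\nabla\delta|^2+c_2\,\delta\Delta\delta+2|\nabla m|^2\big)+\mathcal T_1,\qquad|\mathcal T_1|\le C\delta^{-5/2}.
\end{equation}
If $\delta(x')$ is not small, (\ref{point}) follows from Lemma \ref{basic}(1). Now
\[
\int_{|x'|<r_0}\frac{\Delta\delta}{\delta^{3}}=3\int_{|x'|<r_0}\frac{|\nabla\delta|^2}{\delta^{4}}+O(1),\qquad2|\nabla m|^2=2\nabla f\cdot\nabla g+\tfrac12|\nabla\delta|^2 ,
\]
and $c_1+3c_2+\frac12=\beta$. Thus
\begin{equation}\label{rest}
\mathcal F-\mathcal F_{\rm loc}=\int_{|x'|<r_0}\mathcal T_1\,dx'+O(1).
\end{equation}
The theorem follows, since $\int\delta^{-5/2}\ge1/C$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

In view of (\ref{rest}), we have to find the limit of $\mathcal T_1$ on the scale $|x'|\sim\sqrt\eps$. We regard $w$ and $W$ as functions of $X=(X_0,X')\in\R^3$ which do not depend on $X_0$. For a compactly supported vector field $G\in L^2(\R^3)$, define the reduced energy
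\[
q_w(G):=\sup_{v\in C_c^\infty(\R^3)}\int_{\R^3}\Big(2G\cdot\nabla v-\frac{|\nabla v|^2}{w}\Big).
\]
Let $\bar\varphi(y)=\int\varphi(y,z)\,dz$, a radial function of integral one. Given $X_*\in\R^2$, let $\bar\varphi_s(X)=s^{-3}\bar\varphi\big((X-(0,X_*))/s\big)$.

\begin{prop}\label{fp}
For every $X_*$ there are numbers $k_3,k_1,\rho(X_*)$ such that
\[
\sum_\alpha q_w(\bar\varphi_se_\alpha)=k_3s^{-3}+k_1s^{-1}+\rho(X_*)+o(1)\qquad\text{as }s\to0.
\]
Moreover $0<c(\Theta)<\infty$ and $\frac12\int_{\R^2}\rho\,w^{-2}\,dX'=-c(\Theta)$.
\end{prop}

\begin{prop}\label{limit}
For every $X_*\in\R^2$,
\[
\lim_{\eps\to0}\eps^{5/2}\,\mathcal T_1(\sqrt\eps X_*)=\frac{\rho(X_*)}{2w(X_*)^2}.
\]
\end{prop}

\subsection{Computation of $\int\rho\,w^{-2}$}

\begin{proof}[Proof of Proposition \ref{fp}]
The operator $\dv(w^{-1}\nabla)$ has no positive Green function in $\R^3$, so we first add a mass $\nu\in(0,1]$. Define $q^\nu_w$ as $q_w$, with $|\nabla v|^2+\nu^2v^2$ in place of $|\nabla v|^2$. Then $q_w^\nu\uparrow q_w$ as $\nu\to0$. The substitution $v=w^{1/2}\tilde v$ gives
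\[
\int\frac{|\nabla v|^2}{w}=\int\big(|\nabla\tilde v|^2+W\tilde v^2\big).
\]
So $-\Delta+W$ is nonnegative, both in $\R^2$ and in $\R^3$, and has no null vector in $L^2(\R^3)$. Let $g^\nu$ be the kernel of $(-\Delta+W+\nu^2)^{-1}$ in $\R^3$, and let $\mathcal G^\nu(X,Y)=w(X)^{1/2}g^\nu(X,Y)w(Y)^{1/2}$. Then $q_w^\nu$ is the quadratic form with kernel $\nabla_X\nabla_Y\mathcal G^\nu$.

Step 1. The coefficients are analytic and the dimension is odd. By Hadamard's construction of the elementary solution (\cite{H}; see also \cite[Ch.~5]{G}), near the diagonal
\[
\mathcal G^\nu(X,Y)=\frac{a^\nu(X,Y)}{|X-Y|}+k^\nu(X,Y).
\]
Here $a^\nu$ is analytic and symmetric, and
\[
a^\nu=(4\pi)^{-1}(w(X)w(Y))^{1/2}\big(1+O(|X-Y|^2)\big).
\]
It is determined locally by the coefficients and depends continuously on them and on $\nu\ge0$. The remainder $k^\nu$ is smooth and symmetric, and solves $\dv(w^{-1}\nabla k)=\nu^2k/w$ in each variable. Put
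\[
\gamma^\nu(X')=\frac{k^\nu(X,X)}{w(X)},\qquad\rho^\nu(X')=\sum_\alpha\partial_{X_\alpha}\partial_{Y_\alpha}k^\nu\big|_{Y=X}.
\]
The equation for $k^\nu$ gives
\begin{equation}\label{eom}
\tfrac12\,w\dv\big(w^{-1}\nabla(w\gamma^\nu)\big)=\rho^\nu+\nu^2w\gamma^\nu .
\end{equation}
We claim that
\begin{equation}\label{dom}
|\rho^\nu|/w+\nu^2|\gamma^\nu|\le C\ell^{-3},\qquad\ell:=\min(w^{1/2},1/\nu).
\end{equation}
To see this, rescale a ball of radius $\ell/C$ about the given point to unit size, and divide $w$ by its value at the centre. The weights now range in a compact family of positive polynomials, and the mass is at most one. The kernels $\nabla_X\nabla_Y\mathcal G^\nu$ and $\nu^2\mathcal G^\nu$ define uniformly bounded operators on $L^2$ of the ball, because $q_w^\nu(G)\le\int w|G|^2$ and $-\Delta+W\ge0$. The same is true of their singular parts, by Calder\'on--Zygmund theory. Hence it is true of $\nabla_X\nabla_Yk^\nu$ and $\nu^2k^\nu$. These two kernels solve elliptic systems in each variable; indeed $p=\nabla k$ satisfies $\Delta p-\nabla(p\cdot\nabla\log w)=\nu^2p$. Interior estimates bound them together with all their derivatives, which proves (\ref{dom}).

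As $\nu\to0$, $q_w^\nu\to q_w$ and $\nu^2(-\Delta+W+\nu^2)^{-1}\to0$ strongly. By the bounds just proved, $\nabla_X\nabla_Yk^\nu$ converges locally uniformly to a smooth kernel, and $\nu^2k^\nu\to0$. Set $\rho=\lim\rho^\nu$. The smooth kernel contributes $\rho(X_*)+o(1)$ to $\sum_\alpha q_w(\bar\varphi_se_\alpha)$. Taking $(0,X_*)$ as origin, the singular part contributes
\[
s^{-3}\iint\nabla\bar\varphi(X)\cdot\nabla\bar\varphi(Y)\,\frac{a^0(sX,sY)}{|X-Y|}\,dX\,dY .
\]
The integral is a smooth even function of $s$. This proves the first assertion.

Step 2. Let $W_\lambda$ be the potential associated with the weight $w+\lambda-1$. Then $W_\lambda(X')=\lambda^{-1}W(X'/\sqrt\lambda)$, and
\[
\dot W:=\partial_\lambda W_\lambda\big|_{\lambda=1}=-\tfrac12\,w\dv(w^{-1}\nabla w^{-1})=O\big((1+|X'|)^{-4}\big).
\]
Multiply (\ref{eom}) by $\frac12w^{-2}\zeta_0(\nu X')$, where $\zeta_0$ is a cut-off equal to one near $0$, and integrate over $\R^2$. By (\ref{dom}) and dominated convergence, the right side tends to $\frac12\int\rho w^{-2}$. On the left we integrate by parts twice. Where the cut-off differs from one we have $|\gamma^\nu|\le C\nu$, so removing it costs $O(\nu^3)$. Thus
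\begin{equation}\label{half}
\frac12\int\rho\,w^{-2}=-\frac12\lim_{\nu\to0}\int\gamma^\nu\,\dot W .
\end{equation}
Now $\gamma^\nu$ is the value on the diagonal of $g^\nu-(4\pi|X-Y|)^{-1}$. The Fourier transform in $X_0$ gives
\[
\gamma^\nu(X')=-\frac\nu{4\pi}+\frac1\pi\int_0^\infty(\sR_\kappa-\sR_\kappa^0)(X',X')\,d\xi,\qquad\kappa=\sqrt{\xi^2+\nu^2}.
\]
Here
\[
\sR_\kappa-\sR^0_\kappa=-\sR^0_\kappa W\sR^0_\kappa+\sR^0_\kappa W\sR_\kappa W\sR^0_\kappa
\]
has a continuous kernel, which is $O(\kappa^{-2})$ for $\kappa\ge\nu$, uniformly in $X'$. So (\ref{half}) becomes
\begin{equation}\label{I}
\begin{gathered}
\frac12\int\rho\,w^{-2}=-\frac1{2\pi}\lim_{\nu\to0}\int_0^\infty\mathcal I\big(\sqrt{\xi^2+\nu^2}\big)\,d\xi,\\
\mathcal I(\kappa):=\Tr\big[(\sR_\kappa-\sR^0_\kappa)\dot W\big].
\end{gathered}
\end{equation}

Step 3. Since $W_\lambda\in L^2(\R^2)$, the operator $\mathsf K=(\sR^0_\kappa)^{1/2}W_\lambda(\sR^0_\kappa)^{1/2}$ is Hilbert--Schmidt. It is of class $C^1$ in $(\lambda,\kappa)$ for that norm, and $I+\mathsf K$ is positive and invertible. Let $\mathcal D(\lambda,\kappa)=\Tr[\log(I+\mathsf K)-\mathsf K]$. Then $d\mathcal D=\Tr[((I+\mathsf K)^{-1}-I)\,d\mathsf K]$ and $\partial_\kappa\mathsf K=-\kappa(\sR^0_\kappa\mathsf K+\mathsf K\sR^0_\kappa)$. At $\lambda=1$ this gives
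\[
\partial_\lambda\mathcal D=\mathcal I(\kappa),\qquad\partial_\kappa\mathcal D=2\kappa\Tr\big[\sR^0_\kappa W\sR_\kappa W\sR^0_\kappa\big].
\]
By scaling, $\mathcal D(\lambda,\kappa)=\mathcal D(1,\kappa\sqrt\lambda)$. Therefore
\[
\mathcal I(\kappa)=\kappa^2\|\sR_\kappa^{1/2}W\sR^0_\kappa\|_{HS}^2>0 .
\]
By Fatou's lemma and (\ref{I}), $\mathcal I$ is integrable. In polar coordinates, the average of the integral in (\ref{I}) over $0<\nu<\nu_1$ is
\[
\int_0^\infty\mathcal I(\kappa)\,\frac\kappa{\nu_1}\arcsin\Big(\min\Big(1,\frac{\nu_1}\kappa\Big)\Big)\,d\kappa .
\]
This tends to $\int_0^\infty\mathcal I=2\pi c(\Theta)$ as $\nu_1\to0$, by dominated convergence.
\end{proof}

\subsection{Limit of the remainder}

\begin{proof}[Proof of Proposition \ref{limit}]
Let $\delta_*=\delta(\sqrt\eps X_*)$ and $s=\delta_*/\sqrt\eps$. Let $N$ be the dilated domain of Section 1.3 at the point $\sqrt\eps X_*$. Since $s^2\ge\delta_*$, it is a $\mu$-gap with $\mu=\sqrt K\,s$. We use this value of $\mu$, so that $sL$ is constant. In the variable $Y=sy$,
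\[
\hat\delta(Y/s)\longrightarrow\hat w(Y):=w(X_*+Y')/w(X_*)\qquad\text{in }C^2_{\rm loc}(\R^3),
\]
while the slopes $\nabla_y\hat f$, $\nabla_y\hat g$ tend to zero locally uniformly. For a field $G$ on $S$ put $G^s(Y,z)=s^{-3}G(Y/s,z)$, componentwise. Then $\la G,G'\ra=s^3\la G^s,G'^s\ra$. We find the limit of $s^{-3}$ times each term of (\ref{E}). Vector fields on $\R^3$ are identified with one-forms, and $P_3$ is the projection onto gradients.

Step 1. For $\omega=dy_\alpha\wedge dz$, the $z$-independent mode of $U$ is $P_3(\bar\varphi e_\alpha)\wedge dz$. For $\omega=dy_\alpha\wedge dy_{\alpha'}$ it is zero. By Lemma \ref{slab}, $|U^s|\le C(s+|Y|)^{-3}$, and $U^s\to u\wedge dz$ for $Y\neq0$. Here $u$ is the dipole field $P_3(e_\alpha\times\text{Dirac mass})$ in the first case, and $u=0$ in the second. The potentials $A[\varphi\omega]$, $B[\varphi\omega]$, multiplied by $s$, converge in the same way to those of the dipole, or to zero.

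For $|y|\ge1$ we have $1+\partial_z\psi=\hat\delta$, and $\nabla_y\psi\to0$. Hence on forms containing $dz$ the matrix $a$ converges to the scalar $1/\hat w(Y)$. Likewise $b_1$ and $b_2$ converge to the terms of degrees one and two in the Taylor series of $1/\hat w$ at $0$.

Since $t$ is comparable to $s+|Y|$, (\ref{b}) shows that the rescalings of
\[
tb^\pm U,\qquad b^+U,\qquad(b_1-b^-)U,\qquad t^{-1}(b_1-b^-)U
\]
are bounded by $C\min(|Y|^{-1},|Y|^{-2})$. So they converge in $L^2$. The rescaled integrand of $\la(b^+-b_2)U,U\ra$ is bounded by the square of this function, so it converges in $L^1$.

The $L^2$ limits have the form $G(Y)\wedge dz$. On such forms $P$ acts as $P_3$, and $A[\cdot]$, $B[\cdot]$ give the scalar and vector potentials of the Helmholtz decomposition. These operations commute with scaling. By (\ref{wt}),
\[
\|t\nabla A[G]\|+\|t\nabla B[G]\|+\mu\|A[G]\|+\mu\|B[G]\|\le C\|tG\|
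\]
uniformly in $\mu$. Approximating the limits by their restrictions to $|Y|>\sigma$ and letting $\sigma\to0$, we conclude that the rescalings of
\[
tV^\pm,\qquad V^+,\qquad P(b_1-b^-)U,\qquad h,\qquad h^*,\qquad r
\]
converge in $L^2$. Their limits again have the form $G(Y)\wedge dz$, and are determined by $u$, $\hat w$ and the fixed cut-offs. Consequently every term of (\ref{E}) other than $Z$, divided by $s^3$, has a limit determined by these data.

Step 2. Let $r^s\to r_\infty\wedge dz$. We claim that
\begin{equation}\label{Zlim}
s^{-3}Z\longrightarrow q_{\hat w}(r_\infty).
\end{equation}
This is where the two inequalities of \cite{BLY} enter. As $Z^{1/2}$ is a seminorm in $r$ bounded by $C\|r\|$, we may assume $r^s=r_\infty\wedge dz$. For $A'\in C_c^\infty(N)$, let $v(y)=\int_{\hat f}^{\hat g}A'_3\,dz$ be the voltage across the gap. It is defined on $|y|<n/s$, for any fixed $n$ and small $\eps$. We have
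\[
\partial_\alpha v=\int_{\hat f}^{\hat g}(dA')_{\alpha3}\,dz,
\]
and for $|y|<2L$ this also equals $\int(\Phi^*dA')_{\alpha3}\,dz$. Thus $\la r,\Phi^*dA'\ra$ depends only on $\nabla v$. The Cauchy--Schwarz inequality on each vertical segment gives
\[
\|dA'\|^2\ge\int_{|y|<n/s}|\nabla v|^2/\hat\delta .
\]
After scaling we obtain, for all large $n$,
\[
\limsup s^{-3}Z\le\sup_{v\in H^1(|Y|<n)}\int_{|Y|<n}\Big(2r_\infty\cdot\nabla v-\frac{|\nabla v|^2}{\hat w}\Big).
\]
As $n\to\infty$, weak compactness bounds the limit of the right side by the supremum over all $v\in H^1_{\rm loc}(\R^3)$ of finite energy. Such $v$ can be approximated in energy by bounded functions. These can in turn be approximated by compactly supported ones, since $n^{-2}\int_{|Y|<n}\hat w^{-1}\to0$. So this supremum is $q_{\hat w}(r_\infty)$.

Conversely, given $v\in C_c^\infty(\R^3)$, take
\[
A'=s^2v(sy)\,d\overline w,\qquad\overline w=(z-\hat f)/\hat\delta,
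\]
in the gap, and $A'=0$ elsewhere. Its tangential part vanishes on both graphs, so $dA'\in\mathcal X(N)$. Its voltage is $s^2v(sy)$. Since the slopes tend to zero, $s^{-3}\|dA'\|^2\to\int|\nabla v|^2/\hat w$. Also $s^{-3}\la r,\Phi^*dA'\ra=\int r_\infty\cdot\nabla v$. This proves (\ref{Zlim}).

Step 3. By Steps 1 and 2, $s^{-3}\mathcal E(\omega)$ has a limit. It is zero when $\omega$ does not contain $dz$, because then $u=0$. Denote by $\mathcal E_\alpha$ the limit for $\omega=dy_\alpha\wedge dz$.

To identify it, carry out the computation of Lemma \ref{energy} within the class of $z$-independent forms $G(y)\wedge dz$. Take the source $\bar\varphi\,dy_\alpha\wedge dz$, the scalar coefficient $a=1/\hat w(sy)$, and the competitors $dv\wedge dz$ with $v\in C_c^\infty(\R^3)$. The energy of this problem is
\[
q_{\hat w(s\,\cdot)}(\bar\varphi e_\alpha)=s^3q_w(\bar\varphi_se_\alpha)/w(X_*).
\]
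The bounds (\ref{b}) hold, with $b_j$ the Taylor terms of $1/\hat w(sy)$. The identities (\ref{Z}), (\ref{Q}) and (\ref{E}) are unchanged, and now $Z=q_{\hat w(s\,\cdot)}(r)$. The data $u$, $\hat w$ and the cut-offs in Step 1 are the same as before, and (\ref{Zlim}) follows at once from the $L^2$ convergence of $r^s$. Hence
\[
s^3q_w(\bar\varphi_se_\alpha)/w(X_*)=k'+k''s^2+\mathcal E_\alpha s^3+o(s^3)
\]
with constants $k',k''$. Comparison with Proposition \ref{fp} gives $\sum_\alpha\mathcal E_\alpha=\rho(X_*)/w(X_*)$. By (\ref{tau}),
\[
\mathcal T_1(\sqrt\eps X_*)=\delta_*^{-4}s^3\Big(\frac{\rho(X_*)}{2w(X_*)}+o(1)\Big).
\]
Since $\delta_*^{-4}s^3=\eps^{-3/2}/\delta_*$ and $\delta_*/\eps\to w(X_*)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Substitute $x'=\sqrt\eps X'$ in (\ref{rest}). By (\ref{point}), $\eps^{5/2}|\mathcal T_1(\sqrt\eps X')|\le Cw(X')^{-5/2}$, which is integrable over $\R^2$. Dominated convergence and Propositions \ref{limit} and \ref{fp} give
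\[
\eps^{3/2}(\mathcal F-\mathcal F_{\rm loc})\longrightarrow\frac12\int\rho\,w^{-2}=-c(\Theta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Use $\sigma=\delta-\eps$ as radial variable. Up to terms $O(\sigma^2)$,
\[
dx'=2\pi R\Big(1-\frac\sigma R+\frac{3\sigma}{R_1+R_2}\Big)d\sigma,\quad|\nabla\delta|^2=\frac{2\sigma}R,\quad2\nabla f\cdot\nabla g=-\frac{4\sigma}{R_1+R_2}.
\]
Integrating against $(\eps+\sigma)^{-4}$ gives the first three terms in the bracket, with relative error $O(\eps^2)$. Finally $\Theta=I/R$, and scaling in (\ref{defc}) gives $c(I/R)=R^{-1/2}c(I)$.
\end{proof}

\section{Appendix}
{\large\bf Basic properties of the stress tensor}

\medskip
\noindent We prove Lemma \ref{basic}.

\medskip
(1) Since $\mathcal X(N)\subset\mathcal X(\R^4)$, the operator $-H_N$ is the orthogonal projection onto $\mathcal X(\R^4)\ominus\mathcal X(N)$. Elements of this space are closed and co-closed in $N$, so their components are harmonic there. If $\{F_k\}$ is an orthonormal basis of it, then
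\[
H_N(x,\tilde x)=-\sum_kF_k(x)\otimes F_k(\tilde x),
\]
and the series converges in $C^\infty_{\rm loc}(N\times N)$ by Bessel's inequality and interior estimates. The mean value property gives $\omega\cdot H_N(x,x)\omega=\la\varphi\omega,H_N\varphi\omega\ra$, which is the first assertion. The right side is at most $\|\varphi\omega\|^2$ in modulus, and this gives the bound on $T^N$. The tensor $\sum_kF_{ik}F_{jk}-\frac14\sum_{k,l}F_{kl}^2\,I_{ij}$ of a closed and co-closed form $F$ is divergence free. Summing over the basis, we get $\dv T^N=0$.

\medskip
(2) Take the Fourier transform in $x_0$, and write a two-form as the pair of its components $F_{0i}$ and $(F_{23},F_{31},F_{12})$. For $\kappa\ne0$, the map $\mathsf D_\kappa A=(i\kappa A,\curl A)$ on $H_0(\curl,M)$ has closed range $\mathcal X_\kappa$. The projection onto this range is $\mathsf D_\kappa\Gamma_{|\kappa|}\mathsf D_\kappa^*$.

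For $A=(A_0,A')\in C_c^\infty(\R\times M)$, the transform of $dA$ is $\mathsf D_\kappa(\hat A'-\nabla\hat A_0/(i\kappa))\in\mathcal X_\kappa$. The forms with $A_0=0$ and separated variables already span a dense subspace of the direct integral of the $\mathcal X_\kappa$. So this direct integral is $\mathcal X(N)$, and $H_N$ acts on each fibre as
\[
H_\kappa=\mathsf D_\kappa(\Gamma_{|\kappa|}-\Gamma^0_{|\kappa|})\mathsf D_\kappa^* .
\]
As in (1), $-H_\kappa$ is a projection, now onto a space of solutions of $(-\Delta+\kappa^2)F=0$ in $M$. By interior estimates its kernel is smooth in $M\times M$, and is $O((1+|\kappa|)^{-j})$ for every $j$, locally uniformly. Thus the integrals in (\ref{defT}) converge, and $H_N(x,x)=\frac1{2\pi}\int H_\kappa(x,x)\,d\kappa$. The diagonal blocks of this matrix are $-\mathbf E$ and $\mathbf B$. For $1\le i,j\le3$ we obtain
\[
T^N_{ij}=\big(-\mathbf E+(\tr\mathbf B)I-\mathbf B-\tfrac12(\tr\mathbf B-\tr\mathbf E)I\big)_{ij}=T_{ij}.
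\]
Since $T^N$ does not depend on $x_0$, (1) shows that $T$ is divergence free.

\medskip
(3) Cutting off a smooth one-form in a ball of radius $\sigma$ changes its exterior derivative by $O(\sigma)$ in $L^2(\R^4)$. So removing a point does not change $\mathcal X(N)$. In dimension four, $\Psi^*$ is unitary on two-forms. It commutes with $d$, so it maps $\mathcal X(\Psi(N))$ onto $\mathcal X(N)$ and preserves $\mathcal X(\R^4)$. It therefore maps the basis in (1) for $\Psi(N)$ to such a basis for $N$. As $\Psi^*$ acts at a point by $\lambda^2\Lambda^2O^T$, the formula follows.

\medskip
(4) We use the method of images, as in \cite{BM,DC}. Put the origin on the edge, and let $\mathfrak G$ be the group of order $2n$ generated by the reflections in the two faces. For $G$ supported in $N$, we claim that
\[
\Pi_NG=\mathbf 1_N\sum_{O\in\mathfrak G}(\det O)\,O^*\Pi_{\R^4}G .
\]
The right side has the same inner product as $G$ with every $dA$, $A\in C_c^\infty(N)$. It is a limit of forms $\mathbf 1_N\,dA$ with $A\in C_c^\infty(\R^4)$ and $O^*A=(\det O)A$. The tangential part of such an $A$ vanishes on the faces, so $\mathbf 1_N\,dA=d(\mathbf 1_NA)$. Translation into $N$ and mollification show that this form lies in $\mathcal X(N)$. This proves the claim.

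Let $\sigma_x$ be the reflection in $x^\perp$. Differentiating $(4\pi^2|x|^2)^{-1}$, we find that $\Pi_{\R^4}=dd^*(-\Delta)^{-1}$ has convolution kernel $\pi^{-2}|x|^{-4}\Lambda^2\sigma_x$ for $x\ne0$. Hence
\[
H_N(x,x)=\sum_{O\ne I}\frac{(\det O)\,\Lambda^2(O^{-1}\sigma_{Ox-x})}{\pi^2|Ox-x|^4}.
\]
If $O$ is a reflection, then $O^{-1}\sigma_{Ox-x}=I$, and the term does not contribute to (\ref{T33}). If $O$ is the rotation by $2\pi k/n$, then $O^{-1}\sigma_{Ox-x}$ is the reflection fixing $x$ and the edge. For $x$ on the bisector this is $\sigma_{e_3}$. By (\ref{T33}),
\[
T^N_{33}=-\frac3{16\pi^2\varrho^4}\sum_{k=1}^{n-1}\frac1{\sin^4(\pi k/n)}=-\frac3{16\pi^2\varrho^4}\cdot\frac{(n^2-1)(n^2+11)}{45}.
\]
This completes the proof of Lemma \ref{basic}.\hfill$\square$

\end{document}
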